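\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Intermediate Curvature]{Intermediate Curvature, Minimal Slicings, and the Fundamental Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sig}{\Sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{abstract}
We determine in all dimensions which of the standard conditions between positive Ricci curvature and positive scalar curvature are obstructed by a torus factor. By slicing with weighted hypersurfaces which may be singular, we prove the remaining cases $m=2$ and $m=n-2$ of the generalized Geroch conjecture for $m$-intermediate curvature. By using weights to construct metrics, we disprove the conjecture of Gromov and Wolfson on $k$-positive Ricci curvature for every $k$ with $2\leq k\leq n-2$. In fact, for $n\geq5$ every finitely presented group is the fundamental group of a closed $n$-manifold with $2$-positive Ricci curvature.
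\end{abstract}

\maketitle

\section{\bf Introduction}

Two scales of curvature conditions lead from positive Ricci curvature to positive scalar curvature. An $n$-manifold has {\it $k$-positive Ricci curvature} if the sum of the $k$ smallest eigenvalues of the Ricci tensor is positive. It has {\it positive $m$-intermediate curvature} if
\[ C_m=\sum_{i=1}^m\Ric(e_i,e_i)-\sum_{1\leq i<j\leq m}K(e_i,e_j)>0 \]
for all orthonormal $e_1,\ldots,e_m$, where $K$ is the sectional curvature. Thus $C_1$ is the Ricci curvature, $C_2$ is the bi-Ricci curvature of Y. Shen and R. Ye \cite{shy}, and $2C_{n-1}$ is the scalar curvature $R$. On each scale the $j$th condition has been expected to prevent the universal cover from being large in $j$ directions.

For the second scale, S. Brendle, S. Hirsch, and F. Johne \cite{bhj} proved that $T^m\times N^{n-m}$, with $N$ closed, has no metric with $C_m>0$ if $n\leq7$. Their argument needs smooth minimal slices and the inequality $(m-2)(n-m-2)\leq2$. K. Xu \cite{xu} showed that $T^m\times S^{n-m}$ does have such a metric whenever this inequality fails. For $n\geq8$ this leaves $m=1,2,n-2,n-1$. The first case is Myers' theorem and the last is the Geroch conjecture \cite{sy1}, \cite{gl}, \cite{sy2}. In the other two cases the difficulty is that the slices may be singular. Singularities are known to be removable by perturbation in ambient dimension at most $11$ \cite{cmsw}. We have not found a treatment of these two cases in all dimensions.

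For the first scale, a conjecture which goes back to M. Gromov \cite{gr} and J. Wolfson \cite{w} predicts that the universal cover of a closed manifold with $k$-positive Ricci curvature has macroscopic dimension at most $k-1$. For $k=2$ it predicts that the fill radius is bounded and that the fundamental group is virtually free; see \cite{rw}. The conjecture is true for $k=1$ by Myers' theorem, and for $k\geq n-1$ by the recent width theorem for scalar curvature \cite{o1}. The purpose of this paper is to settle the remaining cases on both scales.

Our slicing method comes from the work of R. Schoen and S.-T. Yau \cite{sy2}. There each slice carries a weight, which may be viewed as the length of an extra circle factor, and the positive terms left over in the second variation are spent on controlling the singular set. We use this idea in Section 3, where a superharmonic weight which is large near the singular set pays for keeping the next slice away from that set. In Section 4 we build metrics using warping factors, which resemble such weights. One warping factor converts the positivity of an average into pointwise positivity, and a circle factor which grows near a curve pays for surgery on that curve.

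We now state the main theorems.

\begin{thm}\label{thm:obs}
Let $M$ be a closed oriented manifold of dimension $n\geq4$, and let $m=2$ or $m=n-2$. If there are $\alpha_1,\ldots,\alpha_m\in H^1(M,\Z)$ whose product is nonzero in $H^m(M,\R)$, then $M$ has no metric of positive $m$-intermediate curvature.
\end{thm}

Together with the results quoted above, this shows that for $n\geq8$ and $1\leq m\leq n-1$ the manifold $T^m\times S^{n-m}$ has a metric with $C_m>0$ if and only if $3\leq m\leq n-3$. On the other scale the obstruction disappears.

\begin{thm}\label{thm:torus}
If $2\leq k\leq n-2$, then $T^k\times S^{n-k}$ has a metric of $k$-positive Ricci curvature.
\end{thm}

The universal cover of this manifold has macroscopic dimension $k$, so the conjecture of Gromov and Wolfson is false in all of the remaining cases. For $k=2$ we prove more.

\begin{thm}\label{thm:groups}
In dimensions $n\geq5$ the existence of a metric of $2$-positive Ricci curvature on a closed manifold is preserved by surgery on circles. Every finitely presented group is the fundamental group of a closed $n$-manifold with $2$-positive Ricci curvature.
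\end{thm}

Wolfson \cite{w} proved that $k$-positive Ricci curvature is preserved by surgeries of codimension at least $\max\{n+2-k,3\}$. For $k=2$ this allows connected sums, and Theorem \ref{thm:groups} lowers the codimension by one.

We point out that our treatment of singular sets is close to several recent ones for scalar curvature. Blowing up along the singular set is used in \cite{bhhsz}, \cite{bw}, and \cite{bz}. Pushing the remaining coordinate functions to infinity near the singular set, paid for by distance potentials, is used in \cite{o2}. The prescribed mean curvature slices are Gromov's $\mu$-bubbles \cite{gr}, \cite{cl}. The case $m=2$ adapts the use of harmonic forms on stable hypersurfaces as in \cite{pa}. The surgery follows the outline of \cite{sy1} and \cite{gl2}, and warping along a curve also appears in \cite{ksx}.

\section{\bf Terminology and the slicing identity}

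For a Riemannian manifold $N$ with weight $e^{-\psi}$ we put
\[ R_\psi=R+2\Delta\psi-|\nabla\psi|^2,\qquad \Delta_\psi=\Delta-\langle\nabla\psi,\nabla\,\cdot\,\rangle,\qquad S_\psi=R_\psi-2\kappa, \]
where $\kappa(x)$ is the largest sectional curvature at $x$. Since $C_{n-2}=\frac12R-K(e_{n-1},e_n)$, the condition $C_{n-2}>0$ says that $S_0>0$. For a positive function $u$, direct calculation gives
\begin{equation}\label{eq:weight}
R_{\psi-\log u}=R_\psi-2u^{-1}\Delta_\psi u+|\nabla\log u|^2.
\end{equation}

Let $\Sig\subset N$ be a hypersurface with unit normal $\nu$ and second fundamental form $A$. Its weighted mean curvature is $H=\tr A-\nu(\psi)$. The variation of $H$ with normal speed $u$ is
\[ \delta_uH=-\Delta_\psi u-\big(|A|^2+\Ric(\nu,\nu)+\nabla^2\psi(\nu,\nu)\big)u, \]
where $\Delta_\psi$ is now taken on $\Sig$. The following lemma shows that $S_\psi$ descends to slices with no restriction on the dimension.

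\begin{lem}\label{lem:slice}
If $u>0$ and $\psi'=\psi-\log u$ on $\Sig$, then
\[ S_{\psi'}(\Sig)\geq S_\psi(N)+H^2+|\nabla\log u|^2+2u^{-1}\delta_uH. \]
\end{lem}

\begin{proof}
The Gauss equation and the formula $\Delta_N\psi=\Delta_\Sig\psi+(\tr A)\nu(\psi)+\nabla^2\psi(\nu,\nu)$ give
\[ R_\psi(\Sig)=R_\psi(N)+H^2-|A|^2-2\Ric(\nu,\nu)-2\nabla^2\psi(\nu,\nu). \]
By (\ref{eq:weight}) it follows that
\[ R_{\psi'}(\Sig)=R_\psi(N)+|A|^2+H^2+|\nabla\log u|^2+2u^{-1}\delta_uH. \]
For a plane $P$ tangent to $\Sig$ we have $K_\Sig(P)=K_N(P)+\det(A|_P)$. Thus $2\kappa(\Sig)\leq2\kappa(N)+|A|^2$, and the lemma follows.
\end{proof}

We now describe the objects which will be sliced. We write $\|\cdot\|$ for the trace norm of a linear map, that is, the sum of its singular values.

\begin{defn}
A {\bf slicing datum of dimension $k\geq2$} consists of an oriented Riemannian $k$-manifold $N$, not necessarily complete or connected, a smooth function $\psi$, a closed $2$-form $\Theta$, and a smooth proper map $\Phi:N\to\R^{k-2}$, such that
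\begin{enumerate}
\item[(i)] $I=\int_N\Theta\wedge\Phi^*\varpi\neq0$, where $\varpi$ is a compactly supported form of top degree on $\R^{k-2}$ with integral $1$;
\item[(ii)] $S_\psi$ is bounded below, and $|d\Phi|=o(|\Phi|^2)$ as $|\Phi|\to\infty$;
\item[(iii)] $Q=S_\psi+|\Phi|^2-2\|d\Phi\|$ is positive.
\end{enumerate}
\end{defn}

By Stokes' theorem $I$ does not depend on the choice of $\varpi$. The case $m=n-2$ of Theorem \ref{thm:obs} will be deduced from the next result.

\begin{thm}\label{thm:datum}
There is no slicing datum of any dimension.
\end{thm}

\section{\bf Slicing in the presence of singular sets}

\begin{proof}[Proof of Theorem \ref{thm:datum}]
If $k=2$, then $N$ is compact since $\Phi$ is proper, and it is nonempty by (i). In this case $Q=2\Delta\psi-|\nabla\psi|^2$, which is nonpositive at a maximum of $\psi$. It is therefore enough to show that a datum of dimension $k\geq3$ produces one of dimension $q=k-1$.

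\smallskip
\noindent{\it Step 1: Barriers.} Let $\beta_0:(-2,2)\to\R$ be an odd diffeomorphism which is the identity on $[-1,1]$ and equals $(2-s)^{-2}$ near $2$. Put $\beta(s)=L\beta_0(s/L)$, and on $N_0=\{|\Phi_j|<2L\text{ for all }j\}$ define
\[ \hat\Phi=(\beta(\Phi_1),\ldots,\beta(\Phi_{k-2})). \]
Where $\hat\Phi\neq\Phi$ we have $|\hat\Phi|\geq L$ and $|d\hat\Phi|\leq CL^{-2}|\hat\Phi|^2|d\Phi|$, and the last quantity is $o(1)|\hat\Phi|^2$ as $L\to\infty$. By (ii) and (iii) we may therefore fix $L$ and $\delta_0>0$ so that
\begin{equation}\label{eq:hat}
S_\psi+|\hat\Phi|^2-2\|d\hat\Phi\|\geq\delta_0\quad\text{on }N_0.
\end{equation}
We also arrange that $\pm2L$ are regular values of $\Phi_1$. We write $\hat\Phi=(h,\Phi')$, where $h=\beta(\Phi_1)$.

\smallskip
\noindent{\it Step 2: The slice.} Let $\mathcal K$ be the compact set on which $|\Phi_1|\leq2L$ and $|\Phi_j|\leq3L$ for $j\geq2$. Choose a regular value $c\in(-L,L)$ of $\Phi_1$ and a number $L'<2L$ close to $2L$. We minimize the $\mu$-bubble functional
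\[ \int_{\p E}e^{-\psi}+\int_Eh\,e^{-\psi} \]
among sets of locally finite perimeter which agree with $\{\Phi_1<c\}$ outside $\mathcal K$ and satisfy $\{\Phi_1\leq-L'\}\subset E\subset\{\Phi_1<L'\}$. As usual, the value of the functional is measured relative to that of $\{\Phi_1<c\}$. The level sets of $\Phi_1$ near $\pm2L$ have bounded weighted mean curvature in $\mathcal K$, while $h\to\pm\infty$ there. So these level sets are strict barriers, and a minimizer $E$ does not touch the obstacles (see \cite{cl}).

Let $\Sig=\p E\cap N_0$, and let $\mathcal S$ be the singular set of $\p E$ in $\bar\Sig$. This is a compact set of Hausdorff dimension at most $q-7$, and it is empty if $q<7$ (see \cite{si}). On the regular part we have $H=-h$. The functions $h$ and $|dh|$ are bounded on $\Sig$, and $|d\Phi'|\leq C(1+|\Phi'|)^{3/2}$.

On any relatively compact domain in the regular part, stability provides a first eigenfunction $u>0$ with $\delta_uH+u\,\nu(h)\geq0$. By Lemma \ref{lem:slice},
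\begin{equation}\label{eq:desc}
S_{\psi-\log u}(\Sig)\geq S_\psi+h^2-2\nu(h)+|\nabla\log u|^2.
\end{equation}
We note that $|\nu(h)|+\|d\Phi'|_{T\Sig}\|\leq\|d\hat\Phi\|$. Since $\p E$ is homologous to $\{\Phi_1=c\}$, we also have
\begin{equation}\label{eq:class}
\int_\Sig\Theta\wedge(\Phi')^*\varpi'=\pm I
\end{equation}
for any compactly supported top form $\varpi'$ on $\R^{k-3}$ with integral $1$. If $\mathcal S$ is empty, then (\ref{eq:hat}), (\ref{eq:desc}), and (\ref{eq:class}) show that $(\Sig,\psi-\log u,\Theta,\Phi')$ is a datum. We assume from now on that $\mathcal S\neq\emptyset$, so that $q\geq7$.

\smallskip
\noindent{\it Step 3: A weight near the singular set.} Given $\tau>0$, cover $\mathcal S$ by finitely many balls $B_{r_i}(x_i)$ with $x_i\in\mathcal S$ and $\sum r_i^{q-6}\leq\tau$. Let $\rho_i$ be the distance to $x_i$ in $N$. The mean curvature of $\Sig$ and the gradient of $\psi$ are bounded, so for small $\rho_i$ we have on $\Sig$
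\[ -\Delta_\psi\rho_i^{3-q}\geq(q-3)(1-C\rho_i)\rho_i^{1-q}. \]
Let $G_i\geq0$ be obtained by cutting off $\rho_i^{3-q}$ at a fixed small radius. For every $\Lambda>0$ there is then a constant $C_\Lambda$, independent of $i$ and $\tau$, with $-\Delta_\psi G_i\geq\Lambda G_i-C_\Lambda$. We define
\[ w=1+\sum_ir_i^{q-6}G_i,\qquad v=\sqrt w,\qquad \tilde\Sig=\Sig\setminus\bigcup_i\bar B_{r_i}(x_i). \]
Choose $u$ as in Step 2 on a domain containing the closure of $\tilde\Sig$, and set $\tilde\psi=\psi-\log u-\log v$.

We apply (\ref{eq:weight}) to the change of weight by $v$. This produces the cross term $-2\langle\nabla\log u,\nabla\log v\rangle$, which is absorbed by the term $|\nabla\log u|^2$ left over in (\ref{eq:desc}) together with $|\nabla\log v|^2$. Since $-2v^{-1}\Delta_\psi v=-w^{-1}\Delta_\psi w+2|\nabla\log v|^2$, we obtain
\begin{equation}\label{eq:gain}
S_{\tilde\psi}(\tilde\Sig)\geq S_\psi+h^2-2\nu(h)+\Lambda(1-w^{-1})-C_\Lambda\tau+2|\nabla\log v|^2.
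\end{equation}

\smallskip
\noindent{\it Step 4: The new map.} Let $\xi\geq1$ be a smooth nondecreasing function with $\xi(s)=1$ for $s\leq2$, $\xi(s)=s/3$ for $s\geq4$, and $s\xi'\leq\xi$. Let $\zeta\geq0$ be smooth on $(1,\infty)$, equal to $(s-1)^{-2}$ near $1$, and zero on $[2,\infty)$. On $\tilde\Sig$ we set
\[ Z=\sum_ir_i^{-1}\zeta(\rho_i/r_i),\qquad V=\xi(v)+Z. \]
Let $\chi_i$ be the characteristic function of $B_{2r_i}(x_i)$. Then $w\geq2^{3-q}\sum r_i^{-3}\chi_i$, so for small $\tau$ we have $V=1$ on $\{v\leq2\}$. We have $|\zeta'|\leq C(1+\zeta)^{3/2}$ and $w\leq16V^2$. Hence for any $\theta>0$, if $\tau$ is small enough,
\begin{equation}\label{eq:Z}
|\nabla Z|\leq\tfrac\theta2Z^2+C_\theta\sum_ir_i^{-2}\chi_i\leq\tfrac\theta2Z^2+C_\theta(\max_ir_i)\,w\leq\theta V^2.
\end{equation}

The set $\Phi'(\mathcal S\cap\Sig)$ is closed and has measure zero in $\R^{k-3}$. Fix a point $y_0$ outside it, and put $Y=|\Phi'-y_0|$. There is $c_0>0$ such that $Y\geq c_0$ near $\mathcal S$, and therefore on $\{v>2\}$ once $\tau$ is small. We define
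\[ \tilde\Phi=y_0+V(\Phi'-y_0). \]
This map is proper on $\tilde\Sig$, and it agrees with $\Phi'$ over the ball $B_{c_0}(y_0)$. So (i) follows from (\ref{eq:class}). Condition (ii) follows from (\ref{eq:gain}) and the bound $|d\tilde\Phi|\leq C_\tau(1+VY)^{3/2}$.

It remains to check that $\tilde Q=S_{\tilde\psi}+|\tilde\Phi|^2-2\|d\tilde\Phi\|$ is positive. On $\{v\leq2\}$, (\ref{eq:hat}) and (\ref{eq:gain}) give $\tilde Q\geq\delta_0-C_\Lambda\tau$. On $\{v>2\}$ we use $\|d\tilde\Phi\|\leq V\|d\Phi'\|+Y|\nabla V|$. Taking $\theta=c_0/20$ in (\ref{eq:Z}), we find
\[ 2Y|\nabla V|\leq2|\nabla\log v|^2+\big(\tfrac12+\tfrac1{10}\big)V^2Y^2,\qquad 2V\|d\Phi'\|\leq\tfrac1{10}V^2Y^2+CVY. \]
Since $|\tilde\Phi|^2\geq(VY-|y_0|)^2$, it follows from (\ref{eq:gain}) that on this set
\[ \tilde Q\geq\tfrac34\Lambda-C_\Lambda\tau-C+\tfrac3{10}V^2Y^2-CVY\geq\tfrac34\Lambda-C_\Lambda\tau-C', \]
with $C'$ independent of $\Lambda$ and $\tau$. We first choose $\Lambda$ large and then $\tau$ small. Then $\tilde Q>0$ everywhere, and $(\tilde\Sig,\tilde\psi,\Theta,\tilde\Phi)$ is a datum of dimension $k-1$.
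\end{proof}

For $m=2$ only one slice is needed. We replace the second slice by a closed $1$-form which minimizes an energy with exponent $4/3$. The low exponent is what allows us to cut off the singular set.

\begin{prop}\label{prop:biric}
Let $M^n$ be closed and oriented with $C_2>0$. If $\alpha\in H^1(M,\Z)$, $\omega$ is a closed $1$-form, and $\Theta$ is a closed $(n-2)$-form, then $\omega\wedge\Theta$ vanishes on the class $\alpha\cap[M]$.
\end{prop}

\begin{proof}
Suppose not, and take a volume minimizing integral current in the class $\alpha\cap[M]$. Some component $\Sig$ of its regular set satisfies $\int_\Sig\omega\wedge\Theta\neq0$. It is a two-sided stable minimal hypersurface whose volume in a ball of radius $r$ is at most $Cr^{n-1}$, and its singular set has dimension at most $n-8$ \cite{si}. Hence there are Lipschitz functions $0\leq\vartheta_j\leq1$ with compact support in $\Sig$ such that $\vartheta_j\to1$ and $\int|\nabla\vartheta_j|^4\to0$.

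We minimize $\int_\Sig(1+|\eta|^2)^{2/3}$ among forms $\eta=\omega+d\varphi$ with $\varphi\in W^{1,4/3}_{loc}(\Sig)$ and $d\varphi\in L^{4/3}$. A minimizer exists by convexity, and it is smooth by \cite{to} and Schauder theory. Truncating $\varphi$ and using the $\vartheta_j$, we see that $\int d\varphi\wedge\Theta=0$. Thus $\eta$ does not vanish identically. The vector field $X=(1+|\eta|^2)^{-1/3}\eta^\sharp$ is divergence free and lies in $L^4$.

At a given point choose an orthonormal frame in which $\eta$ is a multiple of the first basis element. Let $B$ be the symmetric matrix $(1+|\eta|^2)^{-1/3}\nabla\eta$. Then $\nabla X=PB$, where $P=\operatorname{diag}(t,1,\ldots,1)$ and $\frac13\leq t\leq1$. Where $X\neq0$ we therefore have
\[ \tr\big((\nabla X)^2\big)-|\nabla|X||^2=(2t-t^2)\sum_{j>1}B_{1j}^2+\sum_{i,j>1}B_{ij}^2\geq c|\nabla X|^2, \]
because $tB_{11}=-\sum_{j>1}B_{jj}$. The inequality also holds almost everywhere on the zero set of $X$, where $t=1$ and $\nabla|X|=0$.

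Now multiply the identity $\dv(\nabla_XX)=\tr((\nabla X)^2)+\Ric_\Sig(X,X)$ by $\vartheta_j^2$, integrate, and add the stability inequality for the function $\vartheta_j|X|$. With $e=X/|X|$, the Gauss equation gives
\[ \Ric_\Sig(e,e)+\Ric(\nu,\nu)+|A|^2=C_2(\nu,e)+|A|^2-|Ae|^2\geq c_1>0. \]
We conclude that
\[ \int\vartheta_j^2\big(c_1|X|^2+c|\nabla X|^2\big)\leq\int\big(4\vartheta_j|\nabla\vartheta_j||X||\nabla X|+|\nabla\vartheta_j|^2|X|^2\big). \]
After absorbing the cross term we have $\int\vartheta_j^2|X|^2\leq C\|X\|_{L^4}^2\|\nabla\vartheta_j\|_{L^4}^2$, which tends to $0$. Thus $X=0$, a contradiction.
\end{proof}

\section{\bf Existence of metrics with $2$-positive Ricci curvature}

Proposition \ref{prop:biric} shows that a metric of $2$-positive Ricci curvature on $T^2\times S^q$ must make use of the sectional curvature term which is subtracted in $C_2$. We will use a nonintegrable horizontal distribution along which the metric resembles a Hessian metric of constant determinant. Such metrics have nonnegative curvature \cite{ca}, and without integrability the Gauss--Bonnet theorem does not apply.

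We write $\lambda_1+\lambda_2$ for the sum of the two smallest eigenvalues of a symmetric form. For a fixed metric this quantity is superadditive.

\begin{lem}\label{lem:block}
Let $\left(\begin{smallmatrix}B&C\\C^T&D\end{smallmatrix}\right)$ be symmetric, with $B$ of size $2\times2$ and $D\geq|B|+\gamma$ for some $\gamma>0$. Then $\lambda_1+\lambda_2\geq\tr B-|C|^2/\gamma$.
\end{lem}

\begin{proof}
The matrix dominates $\operatorname{diag}(B-CC^T/\gamma,\,D-\gamma)$, whose two smallest eigenvalues are those of its first block.
\end{proof}

Let $q\geq2$, let $g_S$ be the unit metric on $S^q$, and consider
\[ g_\e=dr^2+f(r)^2d\theta^2+\e^2w(r)^2g_S \]
for $r$ in a compact interval $J$, with $f,w>0$. The trace of the Ricci tensor of $g_\e$ on the $(r,\theta)$ plane is
\[ \tau=-2\frac{f''}f-q\Big(\frac{w''}w+\frac{f'w'}{fw}\Big), \]
which does not depend on $\e$. The next result says that $\tau$ may be allowed to be negative in the interior of $J$.

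\begin{prop}\label{prop:main}
Assume that $\tau>0$ at the endpoints of $J$. For all small $\e>0$ there is a metric of $2$-positive Ricci curvature on $J\times\R\times S^q$ which is invariant under translation in $\theta$ and equals $g_\e$ near the boundary. There is also a metric of $2$-positive Ricci curvature on $\R^2\times S^q$ which is invariant under all translations of $\R^2$.
\end{prop}

\begin{proof}
Let $z_1,z_2,z_3$ be the first three coordinate functions on $S^q$. We define two Killing fields and a traceless symmetric matrix by
\[ K_1=z_2\p_{z_3}-z_3\p_{z_2},\qquad K_2=z_3\p_{z_1}-z_1\p_{z_3},\qquad \gamma=\begin{pmatrix}z_1&-z_2\\-z_2&-z_1\end{pmatrix}. \]
The nonzero components of $T_{cab}=K_c\gamma_{ab}$ are $T_{211}=T_{121}=T_{112}=z_3$ and $T_{222}=-z_3$. Thus
\begin{equation}\label{eq:T}
T\text{ is totally symmetric},\qquad\sum_bK_b\gamma_{ab}=0,\qquad|T|^2=4z_3^2.
\end{equation}

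Choose functions $\chi(r)$ and $\rho(r)$ with compact support in the interior of $J$ so that $\tau+\chi^2/(q+1)>0$ on $J$ and $\rho=1$ on the support of $\chi$. For the second assertion we take $f=w=\chi=\rho=1$, and then nothing below depends on $r$.

Put $x^1=r$, $x^2=\theta$, and for small $\delta>0$ set
\[ X_1=\p_r+\delta^{-1}\chi K_1,\qquad X_2=\p_\theta+\delta^{-1}\chi fK_2. \]
Let $G_{ab}dx^adx^b$ be the form whose matrix in the frame $\p_r,f^{-1}\p_\theta$ is $e^{2\e^2\phi}\exp(\delta\rho\gamma)$. The function $\phi(r,z)$ will be chosen below, independent of $\e$. We define $g$ by requiring that $X_1,X_2$ be orthogonal to the spheres, that $g(X_a,X_b)=G_{ab}$, and that the spheres have the metric $\e^2w^2g_S$. We will fix $\delta$ first and then let $\e\to0$. Error terms in $\e$ may depend on $\delta$, while error terms in $\delta$ are independent of $\e$.

We compute the Ricci tensor from the Hessians $B^a=\nabla dx^a$. Let $\Gamma^a_{bc}$ be given by the Christoffel formula for $G$, with $X_a$ in place of $\p/\p x^a$. The bracket $[X_1,X_2]$ is vertical and has length $O(\e)$, and $K_1,K_2$ are Killing fields. So for vertical $U,U'$ the Koszul formula gives
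\begin{equation}\label{eq:hess}
\begin{aligned}
B^a(X_b,X_c)&=-\Gamma^a_{bc},\qquad B^a(U,U')=G^{ab}X_b(\log w)\,g(U,U'),\\
B^a(X_b,U)&=-\tfrac12G^{ac}\big(UG_{bc}-g([X_b,X_c],U)\big).
\end{aligned}
\end{equation}
Also $\Delta x^a=D^{-1}X_b(DG^{ab})$, where $D=w^q\sqrt{\det G}$.

\smallskip
\noindent{\it The horizontal trace.} Let $\tau_g$ be the trace of $\Ric$ on the span of $X_1,X_2$. The Bochner formula for $G^{ab}=\langle dx^a,dx^b\rangle$ gives
\[ \tau_g=\tfrac12G_{ab}\Delta G^{ab}-G_{ab}\langle B^a,B^b\rangle-X_a(\Delta x^a). \]
The first term equals $-\Delta\log\sqrt{\det G}+\frac12|dG|^2$, with indices contracted by $G$. The vertical part of $\frac12|dG|^2$ cancels against the mixed components in (\ref{eq:hess}). We are left with
\begin{equation}\label{eq:trace}
\begin{aligned}
\tau_g={}&-\Delta\log\sqrt{\det G}+\tfrac12|XG|^2-|\Gamma|^2-q|X\log w|^2\\
&-X_a(\Delta x^a)-\frac{|[X_1,X_2]|^2}{\det G}.
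\end{aligned}
\end{equation}
Since $\det G=e^{4\e^2\phi}f^2$, this has the form
\[ \tau_g=\tau_\delta-2w^{-2}\Delta_S\phi+O(\e^2), \]
where $\tau_\delta(r,z)$ does not depend on $\e$ or $\phi$, and $\Delta_S$ is the Laplacian of $g_S$.

We now find the average $\bar\tau_\delta(r)$ of $\tau_\delta$ over $S^q$, taking $\phi=0$. By the second identity in (\ref{eq:T}), the function $\Delta x^a$ differs from its value for $g_\e$ by $O(\delta)$, together with its derivative in $r$. The terms of $X_a(\Delta x^a)$ which involve $K_a$ have average zero. In the frame $\p_r,f^{-1}\p_\theta$ the tensor $XG$ is the sum of its value for $g_\e$, the tensor $\chi T$, and a term $O(\delta)$. The terms of $\frac12|XG|^2-|\Gamma|^2$ which are linear in $T$ have average zero. Since $T$ is totally symmetric, it contributes $\frac12\chi T$ to $\Gamma$. The terms quadratic in $T$ are therefore
\[ \chi^2\big(\tfrac12|T|^2-\tfrac14|T|^2\big)=\chi^2z_3^2. \]
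It follows that
\[ \bar\tau_\delta=\tau+\frac{\chi^2}{q+1}+O(\delta). \]
We let $\phi$ be the solution of $2w^{-2}\Delta_S\phi=\tau_\delta-\bar\tau_\delta$ with average zero on each sphere. It vanishes near the boundary, so $g=g_\e$ there. With this choice
\begin{equation}\label{eq:avg}
\tau_g=\tau+\frac{\chi^2}{q+1}+O(\delta)+O(\e^2)
\end{equation}
at every point.

\smallskip
\noindent{\it The mixed components.} Let $U$ be a vector field on $S^q$ of unit length for $g_S$. We substitute (\ref{eq:hess}) into
\[ \Ric(\nabla x^a,U)=(\dv B^a)(U)-U(\Delta x^a). \]
In the first term the second derivatives of $G$ occur in the combination $X_bUG-[X_b,U]G=UX_bG$, and they contribute $-\frac12G^{ac}G^{bd}U(X_bG_{cd})$. In the second term they contribute $G^{ac}G^{bd}U(X_bG_{cd})$. Every other term is either $O(\e^2)$ or a product of a component of $UG$ with a component of $XG$ or $X\log w$. Now $UG=O(\delta)+O(\e^2)$, and $XG$ is bounded. By the second identity in (\ref{eq:T}), we also have $G^{bd}U(X_bG_{cd})=O(\delta)+O(\e^2)$. Hence in an orthonormal frame the mixed block of $\Ric$ is
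\begin{equation}\label{eq:mixed}
\e^{-1}\big(O(\delta)+O(\e^2)\big).
\end{equation}

\smallskip
\noindent{\it Conclusion.} In the coordinates $x/\e$ centered at any point, the metric $\e^{-2}g$ converges smoothly as $\e\to0$ to an $\R^2$-invariant metric. The limit is within $O(\delta)$ in $C^2$ of the product of a plane and a round sphere of radius $w$. Thus for small $\delta$ and $\e$ we may apply Lemma \ref{lem:block} with $\gamma=c\e^{-2}$, where $c>0$ is independent of both parameters. By (\ref{eq:avg}) and (\ref{eq:mixed}),
\[ \lambda_1+\lambda_2\geq\tau+\frac{\chi^2}{q+1}-C\delta-O(\e^2). \]
This is positive if we fix $\delta$ small and then take $\e$ small.
\end{proof}

To use this in a surgery we must first make the normal spheres of a circle thin. A circle factor which grows toward the axis supplies the curvature needed for this.

\begin{prop}\label{prop:neck}
Let $(M^n,g)$ have $2$-positive Ricci curvature, where $q=n-2\geq3$, and let $\sigma$ be an embedded circle with framed normal bundle. There is a metric of $2$-positive Ricci curvature on $M\setminus\sigma$ which equals $g$ outside a small tube, and which near $\sigma$ has the form
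\[ dr^2+c_1r^{-a/2}d\theta^2+c_2r^{2a}g_S,\qquad 0<r<r_1, \]
with constants $a>1$ and $c_1,c_2>0$.
\end{prop}

\begin{proof}
We begin with a deformation of the flat metric $g_0=dw^2+d\theta^2+w^2g_S$. Consider
\[ g_1=B^{-1}dw^2+f^2d\theta^2+w^2g_S, \]
where $B$ and $f$ are functions of $t=-\log w$. Let a dot denote $d/dt$, and put $p=\dot f/f$ and $F=\frac12\dot Bp+B\dot p+Bp(1+p)$. The eigenvalues of $w^2\Ric(g_1)$ in the radial, circle, and sphere directions are
\[ \mu_1=-F+\tfrac q2\dot B,\qquad\mu_2=-F+qBp,\qquad\mu_3=\tfrac12\dot B+Bp+(q-1)(1-B). \]

Let $\varphi$ be a smooth nonincreasing function on $[0,1]$ with $\varphi(B)=1$ for $B\leq\frac14$ and $\varphi(B)=1-B$ for $B\geq\frac12$. For small $\alpha>0$ we solve $\dot B=-\alpha B\varphi(B)$ with $B=\frac12$ at $w=w_0$. We set $f=B^{-1/(4\alpha)}$, so that $p=\varphi/4$. Up to errors which are $O(\alpha)B\varphi$, we then have
\[ \mu_1=-Bp(1+p),\qquad\mu_2=Bp(q-1-p),\qquad\mu_3\geq Bp+\varphi. \]
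Since $q\geq3$ and $p\leq\frac14$, we may fix $\alpha<1$ so small that
\begin{equation}\label{eq:model}
(\lambda_1+\lambda_2)(\Ric(g_1))\geq cB\varphi\,w^{-2}.
\end{equation}
Where $B\leq\frac14$, the function $B$ is a multiple of $w^\alpha$ and $f$ is a multiple of $w^{-1/4}$. There $g_1$ has the asserted form, with $r$ the arc length from the axis and $a=2/(2-\alpha)$.

For $w\geq w_0$ we have $B^{-1}=1+s$, where $s=(w_0/w)^\alpha$. In this region $h=g_1-g_0$ satisfies $|\nabla^jh|\leq Csw^{-j}$ for $j\leq2$, and the right side of (\ref{eq:model}) is at least $c'sw^{-2}$.

In Fermi coordinates about $\sigma$ we have $g=g_0+k$, where $|k|\leq Cw$ and the first two derivatives of $k$ are bounded. On the region $w\geq\sqrt{w_0}$ we have $s\leq w_0^{\alpha/2}$ and
\[ \Ric(g+h)=\Ric(g)+\Ric(g_1)+O(s/w). \]
The metric $g+h$ differs from $g$ by $O(s)$ and from $g_1$ by $O(w)$. By (\ref{eq:model}) and superadditivity, there is therefore $w_1>0$ such that for all small $w_0$ the metric $g+h$ has $2$-positive Ricci curvature on $\sqrt{w_0}\leq w\leq w_1$.

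On $w_1\leq w\leq2w_1$ we cut off $h$. This preserves the condition for small $w_0$, since $h\to0$ in $C^2$ there. On $\sqrt{w_0}\leq w\leq2\sqrt{w_0}$ we cut off $k$, so that the metric becomes $g_1$ for $w\leq\sqrt{w_0}$. On this region the Ricci tensor is $\Ric(g_1)+O(1/w)$. The error is small compared with $sw^{-2}$, because $s$ is comparable to $w_0^{\alpha/2}$ and $\alpha<1$. This completes the proof.
\end{proof}

\section{\bf Application to intermediate curvature problems}

We now prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:obs}]
By Poincar\'e duality there is a closed $(n-m)$-form $\Theta$ on which $\alpha_1\cup\cdots\cup\alpha_m\cap[M]$ is nonzero. For $m=2$ the result follows from Proposition \ref{prop:biric}.

For $m=n-2$, let $F:M\to T^m$ be a smooth map which represents the $\alpha_i$. Let $N\to M$ be the pullback of the covering $\R^m\to T^m$, and let $\tilde F:N\to\R^m$ be the lift of $F$. It is proper and has bounded differential. If $C_{n-2}>0$, then $S_0$ has a positive lower bound on $N$. For small $b>0$ we take $\psi=0$ and $\Phi=b\tilde F$, so that (ii) and (iii) hold. Summing $\varpi$ over the deck transformations shows that
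\[ I=\pm\int_M\Theta\wedge F^*(dt_1\wedge\cdots\wedge dt_m)\neq0. \]
We thus have a slicing datum, in contradiction to Theorem \ref{thm:datum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $q=n-k\geq2$. The invariant metric of Proposition \ref{prop:main} descends to $T^2\times S^q$. We take its product with a flat $T^{k-2}$. Any $k$ Ricci eigenvalues of the product consist of some zeros and at least two eigenvalues of $T^2\times S^q$. Their sum is therefore positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
Let $\sigma$ be a framed circle in a closed manifold with $2$-positive Ricci curvature, and apply Proposition \ref{prop:neck}. If we rescale the region $\ell\leq r\leq2\ell$ by $\ell^{-1}$ and change $\theta$ by a constant factor, the metric becomes
\[ dr^2+r^{-a/2}d\theta^2+\e^2r^{2a}g_S,\qquad1\leq r\leq2, \]
where $\e=\sqrt{c_2}\,\ell^{a-1}$. This number tends to $0$ with $\ell$. The function $\tau$ is positive on $[1,2]$, because it is a sum of two Ricci eigenvalues.

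Extend $f=r^{-a/4}$ and $w=r^a$ to positive functions on $J=[0,2]$, independent of $\ell$, so that near $r=0$ the function $w$ is constant and $f',f''<0$. Then $\tau>0$ at both ends of $J$. We choose $\ell$ so small that Proposition \ref{prop:main} applies. The resulting metric is invariant in $\theta$, so it descends to $J\times S^1\times S^q$ for any period of $\theta$. It attaches smoothly to the outer part of the manifold at $r=2$.

At $r=0$ we close up the circle. Normalizing the period of $\theta$ to be $2\pi$ multiplies $f$ by a constant. Since $f',f''<0$ at $r=0$, we may continue $f$ to negative values of $r$ as a strictly concave function which ends in the form $\sin(r-r_2)$ near some $r_2<0$. We keep $w$ constant. This attaches $D^2\times S^q$ with the product of a positively curved disk and a round sphere, which has positive Ricci curvature. We have now replaced $S^1\times D^{n-1}$ by $D^2\times S^{n-2}$, which proves the first statement.

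The product metric on $S^1\times S^{n-1}$ has $2$-positive Ricci curvature. By the theorem of Wolfson \cite{w} quoted in the introduction, so does a suitable metric on any connected sum of copies of it. Given a finite presentation of a group, we take one copy for each generator and represent the relations by disjoint embedded circles. These have trivial normal bundles since the manifold is orientable. Surgery on these circles produces a closed $n$-manifold with the given fundamental group and with $2$-positive Ricci curvature.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bhhsz} Y. Bi, T. Hao, S. He, Y. Shi, and J. Zhu, {\it A proof for the Riemannian positive mass theorem up to dimension 19}, arXiv:2603.02769.

\bibitem{bz} Y. Bi and J. Zhu, {\it Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{bhj} S. Brendle, S. Hirsch, and F. Johne, {\it A generalization of Geroch's conjecture}, Comm. Pure Appl. Math. 77 (2024).

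\bibitem{bw} S. Brendle and Y. Wang, {\it A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{ca} E. Calabi, {\it Improper affine hyperspheres of convex type and a generalization of a theorem by K. J\"orgens}, Michigan Math. J. 5 (1958).

\bibitem{cl} O. Chodosh and C. Li, {\it Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024).

\bibitem{cmsw} O. Chodosh, C. Mantoulidis, F. Schulze, and Z. Wang, {\it Generic regularity for minimizing hypersurfaces in dimension 11}, arXiv:2506.12852.

\bibitem{gr} M. Gromov, {\it Positive curvature, macroscopic dimension, spectral gaps and higher signatures}, in Functional Analysis on the Eve of the 21st Century, Vol. II, Birkh\"auser, 1996.

\bibitem{gl} M. Gromov and H. B. Lawson, {\it Spin and scalar curvature in the presence of a fundamental group I}, Ann. of Math. 111 (1980).

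\bibitem{gl2} M. Gromov and H. B. Lawson, {\it The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).

\bibitem{ksx} D. Kazaras, A. Song, and K. Xu, {\it Scalar curvature and volume entropy of hyperbolic 3-manifolds}, arXiv:2312.00138.

\bibitem{o1} OpenAI, {\it Positive scalar curvature and uniform codimension-two width}, preprint, 2026, github.com/openai/math.

\bibitem{o2} OpenAI, {\it An integral scalar curvature bound for real simplicial volume}, preprint, 2026, github.com/openai/math.

\bibitem{pa} B. Palmer, {\it Stability of minimal hypersurfaces}, Comment. Math. Helv. 66 (1991).

\bibitem{rw} M. Ramachandran and J. Wolfson, {\it Fill radius and the fundamental group}, J. Topol. Anal. 2 (2010).

\bibitem{sy1} R. Schoen and S.-T. Yau, {\it On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).

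\bibitem{sy2} R. Schoen and S.-T. Yau, {\it Positive scalar curvature and minimal hypersurface singularities}, Surveys in Differential Geometry 24, arXiv:1704.05490.

\bibitem{shy} Y. Shen and R. Ye, {\it On stable minimal surfaces in manifolds of positive bi-Ricci curvatures}, Duke Math. J. 85 (1996).

\bibitem{si} L. Simon, {\it Lectures on Geometric Measure Theory}, Australian National University, 1983.

\bibitem{to} P. Tolksdorf, {\it Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984).

\bibitem{w} J. Wolfson, {\it Manifolds with $k$-positive Ricci curvature}, in Variational Problems in Differential Geometry, London Math. Soc. Lecture Note Ser. 394, 2012.

\bibitem{xu} K. Xu, {\it Dimension constraints in some problems involving intermediate curvature}, Trans. Amer. Math. Soc. 378 (2025).

\end{thebibliography}

\end{document}
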